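\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\avg}{avg}

\title{The restriction conjecture over non-archimedean local fields\\
for elliptic paraboloids and in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Fourier restriction conjecture is proved for the paraboloid of every
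anisotropic quadratic form in at least two variables over a non-archimedean
local field of characteristic different from two, including the Knapp line.
The full open range is obtained for every paraboloid in three dimensions and
for all compact analytic hypersurfaces with anisotropic second fundamental
form. This settles the three-dimensional restriction problem of Hickman and
Wright modulo the powers of any fixed prime. The proof builds a weight from
an ideal of polynomials on a formal group and establishes a reverse square
function estimate in the corresponding weighted $L^2$ space.
\end{abstract}

\section{Introduction}

The restriction problem can be posed over any local field, and the standard
examples predict the same exponents over all of them. The available tools
depend strongly on the field. Over the real numbers one has cell
decompositions, convexity and elliptic equations. Over the $p$-adic numbers
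these are missing, but wave packets are exact and valuations can take over
part of the role of potential theory.

Let $F$ be a non-archimedean local field with $\operatorname{char}F\ne2$.
Write $\cO$ for its ring of integers, $\varpi$ for a uniformizer and
$\kappa$ for the size of the residue field, so that $|\varpi|=\kappa^{-1}$.
Fix an additive character $e$ that is trivial on $\cO$ and nontrivial on
$\varpi^{-1}\cO$. Let $n=d+1\ge3$, and let $Q$ be a nondegenerate quadratic
form in $d$ variables with coefficients in $\cO$. Define
\[
 Ef(x,t)=\int_{\cO^d}e\bigl(x\cdot\xi+tQ(\xi)\bigr)f(\xi)\dd\xi,
 \qquad (x,t)\in F^d\times F .
\]
The form is \emph{anisotropic} if it has no nontrivial zero. Over
$\mathbb R$ this means that it is definite, so anisotropic forms give the
elliptic paraboloids over $F$.

\begin{theorem}\label{thm:main}
Let $1\le p,q\le\infty$. If $Q$ is anisotropic, then $E$ is bounded from
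$L^p(\cO^d)$ to $L^q(F^n)$ if and only if
\begin{equation}\label{eq:region}
 q>\frac{2n}{n-1}\qquad\text{and}\qquad q\ge\frac{n+1}{n-1}\,p'.
\end{equation}
If $n=3$ and $Q$ is any nondegenerate form, then \eqref{eq:region} is
necessary, and it is sufficient when both inequalities are strict.
\end{theorem}

Over $\mathbb R$, the strict range for the sphere follows from the recent
local smoothing theorem of OpenAI \cite{openai}, for which Wang
\cite{wang} gives an exposition. Chung \cite{chung} added the Knapp line,
and Temur \cite{temur} deduced the square function estimate for elliptic
quadrics. All of these rest on a conserved positive tensor and a
quaternionic Monge--Amp\`ere equation, which are special to the real field.

Hickman and Wright \cite{HW} formulated the restriction and Kakeya problems
over $\Z/N\Z$ and related them to their $p$-adic versions. They obtained
the Stein--Tomas estimate and treated the plane for prime power moduli.
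Arsovski \cite{arsovski} proved the $p$-adic Kakeya conjecture, Salvatore
\cite{salvatore} treated local fields of positive characteristic, and Dhar
\cite{dhar} proved maximal Kakeya bounds over $\Z/N\Z$. To our knowledge,
the full restriction range has not been obtained before over a
non-archimedean field in any dimension $n\ge3$.

Put $q_c=2n/(n-1)$, and let $B(R)$ be the ball of radius $R$ about the
origin of $F^n$. Theorem~\ref{thm:main} comes from the following estimate.

\begin{theorem}[Critical local estimate]\label{thm:critical}
Suppose that $Q$ is anisotropic or that $n=3$. For $\epsilon>0$ and $R\ge1$,
\begin{equation}\label{eq:critical}
 \norm{Ef}_{L^{q_c}(B(R))}\lesssim_\epsilon R^\epsilon\norm f_{q_c}.
\end{equation}
If $Q$ is anisotropic, $R=\kappa^{2j}$, and $\theta$ runs over the cosets
of $\varpi^j\cO^d$ in $\cO^d$, then also
\begin{equation}\label{eq:square}
 \norm{Ef}_{L^{q_c}(B(R))}\lesssim_\epsilon R^\epsilon
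 \Bigl\|\Bigl(\sum_\theta|E(f\one_\theta)|^2\Bigr)^{1/2}\Bigr\|_{L^{q_c}(B(R))}.
\end{equation}
\end{theorem}

For example, let $N$ be a power of a prime $\mathsf p$. Apply
\eqref{eq:critical} over $\mathbb Q_{\mathsf p}$, with $R=N$, to functions
of $\xi$ modulo $N$. This gives
\[
 \sum_{(x,t)\in(\Z/N\Z)^3}\Bigl|\frac1{N^2}\sum_{\xi\in(\Z/N\Z)^2}
 f(\xi)e^{2\pi i(x\cdot\xi+t\,\xi\cdot\xi)/N}\Bigr|^3
 \le C_{\mathsf p,\epsilon}N^{\epsilon}\,\frac1{N^2}\sum_\xi|f(\xi)|^3,
\]
which is the critical three-dimensional estimate in the problem of
\cite{HW} for these moduli. A sum of four squares is anisotropic over
$\mathbb Q_2$, so for powers of two we obtain dimensions four and five as
well. The argument is also stable under perturbation of the phase.

\begin{theorem}\label{thm:curved}
Let $\Sigma\subset F^n$ be a compact analytic hypersurface whose second
fundamental form is anisotropic at every point. Its extension operator is
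bounded from $L^p(\Sigma)$ to $L^q(F^n)$ when both inequalities in
\eqref{eq:region} are strict.
\end{theorem}

Isotropic forms in three or more variables are not covered, and every form
in five or more variables over $F$ is isotropic. Our constants depend on
$F$, so nothing is claimed for a growing residue field. The real problem for
indefinite forms is not addressed.

To prove Theorem~\ref{thm:critical}, we majorize the indicator of a level
set $X$ by a weight $V$ with nearly the same $L^n$ norm. This weight is
defined on all boxes. If it is at least one on a product of $n$ sets of
density $\lambda$ inside a box, then it is at least $\lambda$ on the whole
box, up to a logarithm. Iterating a Kakeya maximal estimate would give only
$\lambda^n$. The idea of using a potential on an enlarged space is taken
from \cite{openai}. Here the enlarged space is a formal group and the
potential is the valuation of an ideal. The embedding into a formal group
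goes back to \cite{arsovski,salvatore}, and the monomial count used with it
is close to that of Nie and Wang \cite{NW}.

An entropy argument then extends the bound from product sets to all sets
that have density $\lambda$ on lines in transverse directions. This controls
the broad part of $Ef$ in $L^2(V)$. The decomposition into broad and narrow
parts follows Bourgain and Guth \cite{BG} and Guth \cite{guth}. The passage
from parallel lines to waves is the induction on scales of
\cite{BCT,guth-short}.

\subsection*{Conventions and organization}

Vectors carry the maximum norm, and Haar measure gives $\cO$ mass one. All
radii are powers of $\kappa$. For a radius $\rho$ and an $\cO$-module $M$,
write $\rho M=\{sy:|s|\le\rho,\ y\in M\}$. A \emph{lattice} is a compact
open $\cO$-submodule, and a \emph{box} is a coset of a lattice. The dual of
a lattice $\Lambda$ is
$\Lambda^*=\{y:|y\cdot z|\le1\text{ for all }z\in\Lambda\}$. Unit cubes are
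cosets of $\cO^n$, and $Ef$ is constant on each of them. Put
\[
 \gamma(\xi)=(\xi,Q(\xi)),\qquad \omega(\xi)=(-\nabla Q(\xi),1),\qquad
 \langle\xi,\eta\rangle=\nabla Q(\xi)\cdot\eta,\qquad f_S=f\one_S .
\]
For anisotropic $Q$, compactness gives $|Q(\xi)|\asymp|\xi|^2$. Implicit
constants may depend on $F$, $Q$, the exponents and $\epsilon$.

We begin with necessity. We then construct the weight, prove the transverse
estimate, and deduce Theorem~\ref{thm:critical}. The last two sections give
the global estimates.

\section{Necessary conditions}

Both examples can be computed exactly.

\begin{proposition}\label{prop:necessary}
If $E:L^p\to L^q$ is bounded, then \eqref{eq:region} holds.
\end{proposition}

\begin{proof}
Expanding the square and integrating in one variable gives
\[
 |E1(x,t)|^2=\int_{h\in\cO^d,\ |t\nabla Q(h)|\le1}e(x\cdot h+tQ(h))\dd h .
\]
For $|t|$ large and $x\in t\nabla Q(\cO^d)$, the integrand equals one and
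the integral is comparable to $|t|^{-d}$. Hence $E1\in L^q$ requires
$d-dq/2<-1$, that is, $q>q_c$.

If $f$ is the indicator of $\{|\xi|\le r\}$, then $Ef=r^d$ for
$|x|\le r^{-1}$ and $|t|\le r^{-2}$. Thus $r^{d-(d+2)/q}\lesssim r^{d/p}$.
Letting $r\to0$ gives the second condition.
\end{proof}

\section{Potentials on boxes}

A \emph{potential} on a box $B_0\subset F^n$ assigns a number
$V(B)\in(0,\infty)$ to every box $B\subset B_0$, subject to two conditions.
\begin{itemize}
\item[(V1)] If $B'\subset B$, then $V(B)\le V(B')$.
\item[(V2)] Let $B=z+\bigoplus_i\cO v_i$, let $0\le k_i\le k$ be integers,
and let $\Delta\ge1$. Let $a_i\in\cO/\varpi^{k_i}$ be independent random
variables whose probabilities are rational and at most
$\Delta\kappa^{-k_i}$. Then
\[
 \Ex\,V\Bigl(z+\sum_ia_iv_i+\bigoplus_i\varpi^{k_i}\cO v_i\Bigr)
 \le(k+1)\,\Delta\,V(B).
\]
\end{itemize}
The point of (V2) is that $\Delta$ appears to the first power. The
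definition is invariant under invertible affine maps. We write
$V(z)=V(z+\cO^n)$. The elementary divisor theorem and (V2) with $\Delta=1$
give
\begin{equation}\label{eq:average}
 \avg_{y\in z+\Lambda}V(y+\Lambda')\lesssim\log(2K)\,V(z+\Lambda)
 \qquad(\Lambda'\subset\Lambda\subset K\Lambda').
\end{equation}

\begin{theorem}\label{thm:potential}
Let $R\ge\kappa$, and let $X\subset B(R)$ be a nonempty union of unit
cubes. There is a potential $V$ on $B(R)$ with
\[
 V(z)\ge1\quad(z\in X),\qquad
 \int_{B(R)}V(z)^n\dd z\lesssim(\log R)^{n+1}|X|.
\]
\end{theorem}

The proof occupies this section. Write $R=\kappa^\ell$. After a dilation,
the ambient box is $\cO^n$ and the cubes are the cosets of
$\varpi^\ell\cO^n$. Fix representatives $\mathcal R$ for
$\cO/\varpi^\ell$, and regard $X$ as a subset of $\mathcal R^n$. We use
the elementary bound
\begin{equation}\label{eq:harmonic}
 \sum_{a'\ne a}|a-a'|^{-1}\le k\kappa^k,
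\end{equation}
where $a,a'$ belong to a set of representatives for $\cO/\varpi^k$.

\subsection{The construction}

By Lubin and Tate \cite{LT}, reduced modulo $\varpi$, there are a
commutative formal group law $\oplus$ over $\F_\kappa$ and a ring
homomorphism $a\mapsto[a]$ from $\cO$ to its endomorphisms such that
\[
 [a](T)\equiv(a\bmod\varpi)\,T\pmod{T^2},\qquad[\varpi](T)=T^\kappa .
\]
For $F=\mathbb Q_{\mathsf p}$ and $\varpi=\mathsf p$ one may take
$[a](T)=(1+T)^a-1$.

Let $\fo=\F_\kappa[[u]]$. Let $\mathbf C$ be the completed algebraic
closure of its fraction field, with valuation $\nu(u)=1$. The disc
$\D=\{s\in\mathbf C:\nu(s)\ge1\}$ is an $\cO$-module under these
operations, and
\[
 \nu(s\ominus s')=\nu(s-s'),\qquad \nu([a]s)=|a|^{-1}\nu(s).
\]
Put $u_a=[a]u\in\fo$. Then
\begin{equation}\label{eq:discs}
 \nu(u_a-u_{a'})=|a-a'|^{-1},\qquad
 u_a\oplus[\varpi^k]\D=\{s:\nu(s-u_a)\ge\kappa^k\}.
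\end{equation}

For $z\in\cO^n$ write $[z]s=([z_1]s,\dots,[z_n]s)$. To a box
$B=z+\bigoplus_i\cO v_i\subset\cO^n$ attach
\[
 \widehat B=\{[z]u\oplus[v_1]s_1\oplus\dots\oplus[v_n]s_n:s\in\D^n\}.
\]
Since $u\in\D$, this set depends only on $B$ and increases with $B$. Let
$I\subset\fo[T_1,\dots,T_n]$ be the ideal of polynomials vanishing at
$[x]u$ for every $x\in X$. Define
\[
 V(B)=R^{-1}\min_{P\in I}\ \min_{w\in\widehat B}\nu(P(w)).
\]
In the parameters $s$, the polynomial $P$ becomes a power series
$\sum c_\alpha s^\alpha$ over $\fo$. The inner minimum is therefore
$\min_\alpha(\nu(c_\alpha)+|\alpha|)$, and both minima are attained.

Property (V1) is clear. The cube of $y\in\mathcal R^n$ corresponds to the
polydisc $\nu(w_i-u_{y_i})\ge R$. Polynomials over $\fo$ are
$1$-Lipschitz on $\D^n$, so $V\ge1$ on the cubes of $X$ and $V\ge R^{-1}$
everywhere. The polynomial $\prod_{a\in\mathcal R}(T_1-u_a)$ belongs to
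$I$. It shows that $V$ is finite on every box and, by
\eqref{eq:harmonic}, at most $\ell+1$ on every cube.

\subsection{Level sets}

Powers of $I$ control the size of the level sets.

\begin{lemma}\label{lem:level}
Let $Y\subset\mathcal R^n$ be the set of cubes on which $V\ge\lambda$. Then
$\#Y\le j^n\,\#X$, where $j=\lceil(n\ell+1)/\lambda\rceil$.
\end{lemma}

\begin{proof}
Let $M_Y\subset\fo^Y$ be the image of $\fo[T]$ under evaluation at the
points $[y]u$. The polynomial $\prod_i\prod_{a\ne y_i}(T_i-u_a)$ vanishes
at all of these points except $[y]u$. There its valuation is at most
$n\ell R$, by \eqref{eq:harmonic}. Thus $M_Y\supset u^{n\ell R}\fo^Y$, and
$M_Y$ is free of rank $\#Y$.

Let $\bar I\subset\F_\kappa[T]$ be the reduction of $I$. The same argument
for $X$ shows that $\fo[T]/I$ is free of rank $\#X$. Hence $\bar I$ has
codimension $\#X$. Evaluation on $Y$ maps $I^j$ into
$u^{n\ell R+1}\fo^Y\subset uM_Y$. Therefore $\F_\kappa[T]/\bar I^j$ maps
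onto $M_Y/uM_Y$, and $\#Y\le\operatorname{codim}\bar I^j$.

Fix a monomial order. The codimension of an ideal is the number of
monomials that are not leading monomials of its elements. If $T^\alpha$ is
a leading monomial for $\bar I$, then every multiple of $T^{j\alpha}$ is
one for $\bar I^j$. So if $T^\beta$ is not leading for $\bar I^j$, then
$T^{\lfloor\beta/j\rfloor}$ is not leading for $\bar I$. This gives
$\operatorname{codim}\bar I^j\le j^n\#X$.
\end{proof}

Summing over the $O(\ell)$ dyadic values of $\lambda$ in
$[R^{-1},\ell+1]$ gives the integral bound in
Theorem~\ref{thm:potential}. It remains to verify (V2).

\subsection{The product inequality}

We compare the coefficients of a norm at two radii.

\begin{proof}[Proof of {\rm(V2)}]
Write the probabilities as $m_i(a)/m$ with integers $m_i(a)$ and $m$. Here
$a$ runs over representatives for $\cO/\varpi^{k_i}$. Put
\[
 P_i(s)=\prod_a(s-u_a)^{m_i(a)},\qquad
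 \D_{i,a}=\{s:\nu(s-u_a)\ge\kappa^{k_i}\}.
\]
By \eqref{eq:discs}, the sub-box $B_{\mathbf a}$ indexed by
$\mathbf a=(a_i)$ corresponds to the parameters $s\in\prod_i\D_{i,a_i}$.

Choose an element of $I$ attaining $V(B)$, and let $g(s)$ be the resulting
power series. Truncate it at a sufficiently high degree. We obtain
$g\in\fo[s]$ with
\[
 \min_{\D^n}\nu(g)=RV(B),\qquad
 \nu(g)\ge RV(B_{\mathbf a})\quad\text{on }\prod_i\D_{i,a_i}.
\]
Define
\[
 N(w)=\prod_{P_1(s_1)=w_1}\cdots\prod_{P_n(s_n)=w_n}g(s),
\]
with roots counted by multiplicity. The $P_i$ are monic, so
$N(w)=\sum N_\alpha w^\alpha$ is a polynomial over $\fo$.

Fix a rational $c>(k+1)\Delta$. By \eqref{eq:harmonic}, the least
valuation of $P_i$ on $\D_{i,a}$ is
\[
 \sum_{a'}m_i(a')\min(\kappa^{k_i},|a-a'|^{-1})\le m(k+1)\Delta<cm .
\]
Suppose $\nu(w_i)\ge cm$ for every $i$. The Newton polygon shows that
$P_i-w_i$ has the same number $m_i(a)$ of zeros in $\D_{i,a}$ as $P_i$.
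Hence $\nu(N(w))\ge m^nR\,\Ex V(B_{\mathbf a})$. This holds throughout a
polydisc, so
\begin{equation}\label{eq:coefficients}
 \nu(N_\alpha)+cm|\alpha|\ge m^nR\,\Ex V(B_{\mathbf a})
 \qquad\text{for all }\alpha .
\end{equation}

Next let $\bar g\ne0$ be the reduction of $u^{-RV(B)}g(uz)$, and let
$\bar P_i$ be the monic reduction of $u^{-m}P_i(uz_i)$. The map
$(\bar P_1,\dots,\bar P_n)$ sends $\{\bar g=0\}$ into a proper subvariety
of $\overline{\F}_\kappa^{\,n}$. Choose $w$ with $\nu(w_i)\ge m$ such that
the reduction of $u^{-m}w$ lies outside this subvariety. Every factor of
$N(w)$ then has valuation exactly $RV(B)$. Since $\nu(N_\alpha)\ge0$ and
$c>1$, \eqref{eq:coefficients} gives
\[
 m^nRV(B)=\nu(N(w))\ge\min_\alpha\bigl(\nu(N_\alpha)+m|\alpha|\bigr)
 \ge c^{-1}m^nR\,\Ex V(B_{\mathbf a}).
\]
Let $c$ decrease to $(k+1)\Delta$.
\end{proof}

This proves Theorem~\ref{thm:potential}. The construction is not used again.

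\section{A transverse estimate for potentials}

A set that is rich on lines in several directions need not contain a large
product set. We show that it behaves like one if its coordinates are
revealed in small steps, with random delays between them.

\subsection{Sets that are rich on coordinate lines}

\begin{lemma}\label{lem:lines}
Let $1\le r\le n$ and $G=\kappa^\ell\ge\kappa$. Let $V$ be a potential on
$B=z+\bigoplus_i\cO v_i$. Divide $B$ into boxes $B_x$,
$x\in(\cO/\varpi^\ell)^r$, according to the first $r$ coordinates modulo
$\varpi^\ell$. Suppose that $V(B_x)\ge1$ on a nonempty set $X$. Suppose
also that, for each $i\le r$, the set $X$ meets at most $\#X/(\lambda G)$
lines parallel to the $i$-th axis. Then
\[
 V(B)\gtrsim_\epsilon G^{-\epsilon}\lambda .
\]
\end{lemma}

\begin{proof}
We may assume $G^{-1}\le\lambda\le1$. Fix a large integer $T$, and put
$\ell_j=\lfloor j\ell/T^3\rfloor$ for $0\le j\le T^3$. An
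\emph{$(i,j)$-segment} is obtained by fixing $x_i$ modulo
$\varpi^{\ell_j}$ and fixing all other coordinates.

\smallskip\emph{Regularization.}
The segments form $b=r(T^3+1)$ partitions. Classify the points of $X$ by the
dyadic sizes of the intersections of $X$ with their $b$ segments. Some class
has at least $\#X/\Theta_0$ points, where $\Theta_0=(1+\log_2\#X)^b$.
Repeatedly delete from this class the points of any segment that retains
less than a fraction $(2b\Theta_0)^{-1}$ of its points of $X$. At most
$\#X/(2\Theta_0)$ points are deleted.

Let $X'$ be the remainder, let $\Theta=4b\Theta_0$, and let $\rho_{i,j}$ be
the largest density of $X'$ in an $(i,j)$-segment. Every nonzero density in
such a segment is at least $\rho_{i,j}/\Theta$. Moreover,
\[
 \lambda/\Theta\le\rho_{i,0}\le\dots\le\rho_{i,T^3}=1,\qquad
 \rho_{i,j+1}\le\kappa G^{1/T^3}\rho_{i,j}.
\]

\smallskip\emph{Steps of equal cost.}
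For $0\le s<T^2$, let $j(i,s)$ be the first $j$ with
$\rho_{i,j}\ge(\lambda/\Theta)^{1-s/T^2}$. Put $j(i,s)=0$ for $s<0$ and
$j(i,s)=T^3$ for $s\ge T^2$. Then
\[
 \Theta\,\frac{\rho_{i,j(i,s+1)}}{\rho_{i,j(i,s)}}\le
 \Delta:=\Theta\,(\Theta/\lambda)^{1/T^2}\kappa G^{1/T^3}.
\]
Let $x$ be uniform on $X'$, and let $Y_{i,s}$ be $x_i$ modulo
$\varpi^{\ell_{j(i,s)}}$. For $\mathbf s\in\Z^r$ put
$Y_{\mathbf s}=(Y_{i,s_i})_i$. Let $B_{\mathbf s}$ be the random box that it
determines, and let $h(\mathbf s)$ be its Shannon entropy. Write
$\mathbf e_i$ for the standard basis and $\one=\sum_i\mathbf e_i$.

Given $Y_{i,s_i}$ and all the other coordinates of $x$, the law of
$Y_{i,s_i+1}$ is at most $\Delta$ times the uniform law. By averaging, the
same holds given $Y_{\mathbf s}$. So (V2) applies to the product $\mu'$ of
the marginals of the conditional law $\mu$ of $Y_{\mathbf s+\one}$.
Jensen's inequality gives
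\[
 \Ex_\mu\log V\le\log\Ex_{\mu'}V+\Ex_\mu\log(\mu/\mu').
\]
Taking expectations over $Y_{\mathbf s}$, we obtain
\begin{equation}\label{eq:entropy-step}
 \Ex\log V(B_{\mathbf s+\one})\le\Ex\log V(B_{\mathbf s})
 +\log\bigl((\ell+1)\Delta\bigr)+D(\mathbf s),
\end{equation}
where
\[
 D(\mathbf s)=\sum_i\bigl(h(\mathbf s+\mathbf e_i)-h(\mathbf s)\bigr)
 -\bigl(h(\mathbf s+\one)-h(\mathbf s)\bigr)\ge0 .
\]

\smallskip\emph{Averaging over delays.}
For $\mathbf g\in\Z^r$ put
\[
 S_i(\mathbf g)=\sum_{s\in\Z}
 \bigl(h(s\one-\mathbf g+\mathbf e_i)-h(s\one-\mathbf g)\bigr).
\]
Each term is a conditional entropy of a separate block of digits of $x_i$.
Hence $0\le S_i\le\log G$. Expanding $h(\mathbf s+\one)-h(\mathbf s)$ one
coordinate at a time gives
\[
 \sum_{s\in\Z}D(s\one-\mathbf g)
 =\sum_i\bigl(S_i(\mathbf g)
 -S_i(\mathbf g-\mathbf e_1-\dots-\mathbf e_{i-1})\bigr).
\]
The average of the right side over $\mathbf g\in\{0,\dots,T-1\}^r$ is at
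most $r^2T^{-1}\log G$. Fix a $\mathbf g$ in this cube for which the same
bound holds. Sum \eqref{eq:entropy-step} over $\mathbf s=s\one-\mathbf g$
with $0\le s<T^2+T$. The first box is $B$ and the last is $B_x$, so
\begin{align*}
 -\log V(B)&\le(T^2+T)\log\bigl((\ell+1)\Delta\bigr)+r^2T^{-1}\log G\\
 &\le\log(1/\lambda)+(r^2+3)T^{-1}\log G+O_T(\log(2\ell)).
\end{align*}
Choose $T$ large in terms of $\epsilon$.
\end{proof}

\subsection{Many directions}

Lemma~\ref{lem:lines} involves the smallest of $r$ densities. With many
directions available, we can replace it by a geometric mean.

\begin{lemma}\label{lem:block}
Let $0<\epsilon<1$, let $A\ge n/\epsilon$ be a fixed integer, and let
$G\ge\kappa$. Let $P=M\oplus N$ be a lattice, with $M$ of rank $r$. Let
$\omega_1,\dots,\omega_A$ be primitive vectors of $M$, any $r$ of which
generate a submodule of index $O(G^\epsilon)$. Let $V$ be a potential on a
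coset $B$ of $GM\oplus N$. If $m_i\ge0$ is invariant under
$P+G\cO\omega_i$ for each $i$, then
\[
 \avg_{z\in B}V(z+P)\prod_im_i(z)^{1/A}
 \lesssim G^{5\epsilon}\,V(B)\prod_i\Bigl(\avg_Bm_i\Bigr)^{1/A}.
\]
\end{lemma}

\begin{proof}
Normalize $\avg_Bm_i=1$. There are $G^r$ cosets of $P$ in $B$, so
$m_i\le G^r$. The region where $\prod_im_i\le1$ is handled by
\eqref{eq:average}. Elsewhere $m_i\ge G^{-rA}$. Also
$1\le V(z+P)/V(B)\lesssim G^r\log G$. Up to a power of $\log G$, it
therefore suffices to consider a set $X$ of cosets of $P$ on which
$V\asymp v$ and $m_i\asymp\mu_i$.

Suppose that $X$ meets $\#X/(\lambda_iG)$ cosets of $P+G\cO\omega_i$. Then
$G^{-1}\le\lambda_i\le1$, and the invariance of $m_i$ gives
$\mu_iG^{-r}\#X\lesssim\lambda_i$. Let $\lambda$ be the $r$-th largest of
the $\lambda_i$. The contribution of $X$ to the average is
\[
 \lesssim v\prod_i\lambda_i^{1/A}\le G^{r/A}v\lambda\le G^\epsilon v\lambda .
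\]

Let $M'$ be generated by $r$ of the vectors with $\lambda_i\ge\lambda$, and
let $b\lesssim G^\epsilon$ be its index in $M$. The box $B$ splits into $b$
cosets of $GM'\oplus N$. Each member of $X$ splits into $b$ cosets of
$M'\oplus N$, and $V\gtrsim v$ on these by (V1). One of the large cosets,
say $B'$, contains at least $\#X$ of the small ones. They lie on at most
$b\,\#X/(\lambda G)$ lines in each of the $r$ directions.
Lemma~\ref{lem:lines} and \eqref{eq:average} give
\[
 v\lambda\lesssim bG^\epsilon V(B')\lesssim b^2\log(2b)\,G^\epsilon V(B).
\]
The logarithms are absorbed by one more factor $G^\epsilon$.
\end{proof}

We next apply this estimate to the local energies of waves.

\section{A weighted square function estimate}

In this section $Q$ is anisotropic, or $d=2$ and $Q=\xi_1\xi_2$. A linear
change of variables and a dilation reduce \eqref{eq:critical} for any
nondegenerate isotropic binary form to the second case.

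A \emph{level} is a number $L=\kappa^{2j}\ge1$. A \emph{cap of level $L$}
is a coset $\tau=\xi_0+\Gamma\cO^d\subset\cO^d$. Here $\Gamma=\varpi^j$ in
the anisotropic case, and
$\Gamma=\operatorname{diag}(\varpi^a,\varpi^b)$ with $a,b\ge0$ and $a+b=2j$
in the isotropic case. Thus $Q\circ\Gamma=\varpi^{2j}Q$, and each point
lies in $O(\log2L)$ caps of level $L$. Set
\[
 \cS_Lf=\sum_{\tau\text{ of level }L}|Ef_\tau|^2 .
\]
With $g(h)=|\det\Gamma|\,f(\xi_0+\Gamma h)$, we have
\begin{equation}\label{eq:rescale}
 |Ef_\tau|=|Eg|\circ\Phi_\tau,\qquad
 \Phi_\tau(x,t)=\bigl(\Gamma(x+t\nabla Q(\xi_0)),\varpi^{2j}t\bigr).
\end{equation}
So $|Ef_\tau|$ is invariant under the lattice
$T_\tau=\Phi_\tau^{-1}(\cO^n)$, and
\begin{equation}\label{eq:tube}
 \cO^n+L\cO\omega(\xi)\subset T_\tau\subset B(L)\qquad(\xi\in\tau).
\end{equation}

\begin{theorem}\label{thm:weighted}
If $R$ is a level and $V$ is a potential on a ball $B$ of radius $R$, then
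\[
 \int_B|Ef|^2V\lesssim_\epsilon R^\epsilon\int_B(\cS_Rf)V .
\]
\end{theorem}

In the auxiliary statements below, $V$ is any potential on the ball of
integration.

\subsection{Orthogonality along an affine subspace}

We first note that projections onto frequency boxes cost only a logarithm.

\begin{lemma}\label{lem:projection}
Let $S=\xi_0+\Lambda\subset\cO^d$ be a box with
$\Lambda\supset K^{-1}\cO^d$, and let $B$ have radius at least $K$. Then
\[
 \int_B(\cS_Lf_S)V\lesssim\log(2K)\int_B(\cS_Lf)V .
\]
\end{lemma}

\begin{proof}
We have
$Ef_{\tau\cap S}(x,t)=\avg_{y\in\Lambda^*}e(-y\cdot\xi_0)Ef_\tau(x+y,t)$,
and $\Lambda^*\subset K\cO^d$. Apply Cauchy--Schwarz and move the average
onto $V$. Then use \eqref{eq:average} and (V1).
\end{proof}

Let $\Pi=\xi_0+U$ be an affine subspace of $F^d$ of dimension $k$, with
$\xi_0\in\cO^d$. Put
\[
 M=\cO^n\cap\operatorname{span}_F\omega(\Pi),\qquad
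 P_\rho=\cO^n+\rho M\quad(\rho\ge1).
\]
The module $M$ is a direct summand of $\cO^n$ of rank $k+1$. In the double
integral for $Ef\,\overline{Eg}$, averaging over cosets of $P_\rho$ retains
exactly the pairs with $\gamma(\xi)-\gamma(\xi')\in P_\rho^*$. Since
$(\nabla Q(y),0)\in M$ for $y\in U\cap\cO^d$, these pairs satisfy
\begin{equation}\label{eq:pairs}
 |\langle\xi-\xi',y\rangle|\le|y|/\rho\qquad(y\in U).
\end{equation}
The next lemma is the only step in the proof of
Theorem~\ref{thm:weighted} that needs the hypothesis on $Q$.

\begin{lemma}\label{lem:split}
Let $\rho$ be large, let $f$ be supported within $1/\rho$ of $\Pi$, and let
$B$ have radius at least $\rho$. For a level $L\asymp\rho^{1/2}$,
\[
 \int_B|Ef(z)|^2V(z+P_\rho)\dd z\le\int_B(\cS_Lf)V .
\]
\end{lemma}

\begin{proof}
Let $\xi,\xi'$ lie in the support and satisfy \eqref{eq:pairs}. Then
$\xi-\xi'$ is within $1/\rho$ of some $h\in U$, and
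$|\langle h,y\rangle|\le|y|/\rho$ for $y\in U$. Taking $y=h$ gives
$|2Q(h)|\le|h|/\rho$.

If $Q$ is anisotropic, it follows that $|h|\lesssim1/\rho$. The same bound
holds for $Q=\xi_1\xi_2$ when $k=0$ or $k=2$. When $k=1$, the smaller
coordinate of $h$ is $O(\rho^{-1/2})$, and its index can be chosen to
depend only on $U$.

In every case there is a partition into caps of a level
$L\asymp\rho^{1/2}$ such that each pair $\xi,\xi'$ as above lies in a single
cap. The corresponding functions $Ef_\tau$ are orthogonal on each coset of
$P_\rho$. Finally, $V(z+P_\rho)\le V(z)$.
\end{proof}

\subsection{The broad estimate}

For transverse waves, the weight can be replaced by its value on a plate.

\begin{lemma}\label{lem:broad}
Fix $0<\epsilon<1$ and integers $A\ge n/\epsilon$ and $J\ge1$. Let $G$ be
large, let $K\ge G^{J+1}$, and let $B$ have radius $K$. Suppose that
$\xi_1,\dots,\xi_A\in\Pi\cap\cO^d$, and that any $k+1$ of the vectors
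$\omega(\xi_i)$ generate a submodule of index $O(G^\epsilon)$ in $M$. If
$f_i$ is supported within $G^{-2}$ of $\xi_i$ and within $1/K$ of $\Pi$,
then
\[
 \int_B\prod_i|Ef_i|^{2/A}\,V\lesssim
 G^{5\epsilon J}\sum_i\int_B|Ef_i(z)|^2V(z+P_{G^J})\dd z .
\]
\end{lemma}

\begin{proof}
Let $m_{i,j}(z)$ be the average of $|Ef_i|^2$ over $z+P_{G^j}$. For
$\xi,\xi'$ in the support of $f_i$,
\[
 \bigl(\gamma(\xi)-\gamma(\xi')\bigr)\cdot\omega(\xi_i)
 =\tfrac12\langle\xi-\xi',\,\xi+\xi'-2\xi_i\rangle .
\]
The vector $\xi+\xi'-2\xi_i$ is within $1/K$ of some $y\in U$ with
$|y|\le G^{-2}$. Let $j<J$. For the pairs contributing to $m_{i,j}$,
\eqref{eq:pairs} bounds the displayed quantity by
$|2|^{-1}G^{-j-2}\le G^{-j-1}$. Thus $m_{i,j}$ is invariant under
$G^{j+1}\cO\omega(\xi_i)$.

Write $\cO^n=M\oplus N$, so that $P_{G^j}=G^jM\oplus N$.
Lemma~\ref{lem:block} on each coset of $P_{G^{j+1}}$ gives
\[
 \int_BV(z+P_{G^j})\prod_im_{i,j}^{1/A}\dd z\lesssim
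 G^{5\epsilon}\int_BV(z+P_{G^{j+1}})\prod_im_{i,j+1}^{1/A}\dd z .
\]
Iterate from $j=0$ to $j=J-1$, and bound the last geometric mean by a sum.
\end{proof}

\subsection{Induction on dimension and on scale}

The narrow terms lie near subspaces of smaller dimension, so we use
induction on $k$.

\begin{proposition}\label{prop:step}
Let $0\le k\le d$ and $\epsilon>0$. There is $c>0$ such that the following
holds for all large $K$. If $f$ is supported within $1/K$ of an affine
$k$-plane and $B$ has radius $K$, then
\[
 \int_B|Ef|^2V\lesssim\sum_{K^c\le L\le K}L^\epsilon\int_B(\cS_Lf)V,
\]
where $L$ runs over levels.
\end{proposition}

\begin{proof}
For $k=0$ the support lies in one cap of level comparable to $K$. Let
$k\ge1$, and call the plane $\Pi$. It suffices to obtain the factor
$L^{C\epsilon}$ with an absolute constant $C$, for $\epsilon<1$. Powers of
$\log K$ are harmless, since $L\ge K^c$. Put
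\[
 A=\lceil n/\epsilon\rceil,\qquad J=\lceil2d(A+4)/\epsilon\rceil .
\]
Let $G$ be the largest power of $\kappa$ with $G^{J+1}\le K$. Let $K_1$ be
the largest power of $\kappa$ with $K_1^d\le G^\epsilon$.

Cover the support of $f$ by at most $G^{2d}$ disjoint balls $\tau$ of radius
$G^{-2}$, and choose $\xi_\tau\in\tau\cap\Pi$. Fix a ball $B'\subset B$ of
radius $G^2$. Each $|Ef_\tau|$ is constant on $B'$. Let $a$ be the largest
of these constants, and call $\tau$ \emph{significant} if
$|Ef_\tau|\ge G^{-2d}a$ on $B'$.

Select centres of significant balls one at a time. Require each new centre
to have distance greater than $1/K_1$ from the affine span of any $k$ or
fewer earlier ones. Call $B'$ \emph{broad} if this produces $A$ centres, and
\emph{narrow} otherwise.

\smallskip\emph{Broad balls.}
Let $\tau_1,\dots,\tau_A$ be the selected balls. On $B'$,
\[
 |Ef|^2\le G^{8d}\prod_i|Ef_{\tau_i}|^{2/A}.
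\]
The wedge product of any $k+1$ of the vectors $\omega(\xi_{\tau_i})$ has
norm $\gtrsim K_1^{-k}$. Its reciprocal is the index in $M$ of the module
that they generate, so this index is $O(G^\epsilon)$.

There are at most $G^{2dA}$ possible selections. For each of them apply
Lemma~\ref{lem:broad} on all of $B$. Then apply Lemma~\ref{lem:split} with
$\rho=G^J$, and Lemma~\ref{lem:projection} with $S=\tau_i$. The broad balls
contribute
\[
 \lesssim G^{2d(A+4)+5\epsilon J}\log K
 \sum_{L\asymp G^{J/2}}\int_B(\cS_Lf)V .
\]
The coefficient is $O(L^{13\epsilon})$.

\smallskip\emph{Narrow balls.}
The significant balls lie in the $1/K_1$-neighbourhoods in $\cO^d$ of at
most $2^A$ affine subspaces of dimension at most $k-1$. These neighbourhoods
are boxes, and each $\tau$ is contained in or disjoint from each of them.
The balls outside their union contribute at most $a$ to $|Ef|$.
Inclusion--exclusion therefore gives
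\[
 |Ef|^2\lesssim a^2+\sum_S|Ef_S|^2\qquad\text{on }B',
\]
where $S$ runs over the $O_A(1)$ nonempty intersections of the
neighbourhoods.

We have $a^2\le\cS_{G^4}f$ and $G^4\le K$. Each $S$ is a coset of a lattice
containing $K_1^{-1}\cO^d$, and it lies within $1/K_1$ of a $(k-1)$-plane.
Apply the induction hypothesis to $f_S$ on the balls of radius $K_1$ in
$B'$, and then apply Lemma~\ref{lem:projection}. This yields
\[
 \int_{B'}|Ef_S|^2V\lesssim\log K
 \sum_{K_1^{c'}\le L\le K_1}L^\epsilon\int_{B'}(\cS_Lf)V,
\]
with $c'>0$. Sum over the narrow balls. All the levels that occur lie
between a fixed positive power of $K$ and $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $C(R)$ be the best constant over all $f$, $B$ and $V$. Cauchy--Schwarz
gives $C(R)\le R^{d/2}$.

Let $\tau$ have level $L\le R$. By \eqref{eq:tube}, $\Phi_\tau(B)$ is a
disjoint union of balls of radius $R/L$. The function
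$V\circ\Phi_\tau^{-1}$ is a potential on each of them. By
\eqref{eq:average}, \eqref{eq:rescale} and (V1),
\begin{align*}
 \int_B|Ef_\tau|^2V
 &\lesssim\log(2L)\int_B|Ef_\tau(z)|^2V(z+T_\tau)\dd z\\
 &\le\log(2L)\,C(R/L)\sum_{\theta\subset\tau}\int_B|Ef_\theta|^2V,
\end{align*}
where $\theta$ runs over caps of level $R$. For $R\ge K$, apply
Proposition~\ref{prop:step} with $k=d$ on the balls of radius $K$ in $B$.
We get
\[
 C(R)\le C_\epsilon\sum_{K^c\le L\le K}L^\epsilon(\log2L)^2\,C(R/L).
\]
Fix $K$ so large that
$C_\epsilon\sum_{L\ge K^c}L^{-\epsilon}(\log2L)^2\le1$. Induction on $R$
gives $C(R)\le K^{d/2}R^{2\epsilon}$.
\end{proof}

\subsection{The critical estimate}

We now choose the potential of a level set.

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
We may assume that $R>1$ is a level. Let $X\subset B(R)$ be a nonempty
union of unit cubes. Take $V$ from Theorem~\ref{thm:potential} on the
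larger ball $B(R^2)$. Theorem~\ref{thm:weighted} gives
\begin{equation}\label{eq:level-weighted}
 \int_X|Ef|^2\lesssim R^\epsilon\int_{B(R)}(\cS_Rf)V .
\end{equation}

Put $T(\xi)=\cO^n+R\cO\omega(\xi)$ and $W(\xi)=V(RT(\xi))$. Let $\theta$
have level $R$, and let $\xi\in\theta$ and $z\in B(R)$. Then
$z\in RT(\xi)$. By \eqref{eq:tube}, (V1), and (V2) with point masses,
\[
 V(z+T_\theta)\le V(z+T(\xi))\lesssim R\log R\,W(\xi).
\]
Plancherel gives $\int_{B(R)}|Ef_\theta|^2\le R\norm{f_\theta}_2^2$.
Together with \eqref{eq:average}, these bounds imply
\[
 \int_{B(R)}(\cS_Rf)V\lesssim R^2(\log R)^3\int_{\cO^d}|f|^2W .
\]
For $|t|\le R^2$ we have $V(t\omega(\xi))\ge W(\xi)$. The change of
variables $z=t\omega(\xi)$ shows that
\[
 R^{2n}\int_{\cO^d}W^n\lesssim\int_{B(R^2)}V^n\lesssim(\log R)^{n+1}|X|.
\]
H\"older's inequality now gives
\[
 \int_X|Ef|^2\lesssim R^{2\epsilon}|X|^{1/n}\norm f_{q_c}^2 .
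\]
For $X=\{z\in B(R):|Ef(z)|>s\}$, this is a weak $L^{q_c}$ estimate. There
are only $R^n$ unit cubes in $B(R)$, so the strong norm costs a logarithm.
This proves \eqref{eq:critical}. Applying H\"older's inequality directly in
\eqref{eq:level-weighted} gives \eqref{eq:square} in the same way.
\end{proof}

\section{Global estimates and the Knapp line}

The arguments in this section are non-archimedean versions of the sparse
decomposition of Tao \cite{tao} and the bilinear method of Tao, Vargas and
Vega \cite{TVV}. They are combined as in \cite{chung}.

\subsection{Removal of the local loss}

\begin{proposition}\label{prop:removal}
Estimate \eqref{eq:critical} implies $\norm{Ef}_q\lesssim\norm f_{q_c}$ for
every $q>q_c$.
\end{proposition}

\begin{proof}
Let $\tau\subset\cO^d$ be a ball of radius $1/\rho$. For large $z=(x,t)$
with $|z|\ge\rho^2$,
\begin{equation}\label{eq:decay}
 \Bigl|\avg_{\xi\in\tau}e(z\cdot\gamma(\xi))\Bigr|\lesssim\rho^d|z|^{-d/2}.
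\end{equation}
To see this, split $\tau$ into balls of the largest radius
$r\le|z|^{-1/2}$. On each of them the phase is affine modulo $\cO$, and the
integral vanishes unless $|x+t\nabla Q(\xi)|\le1/r$. This condition forces
$|t|=|z|$ and holds on a set of measure $O(|z|^{-d/2})$. For bounded $z$
the estimate is trivial.

Take at most $N$ balls $z_i+B(\rho)$ whose centres are
$(N\rho)^2$-separated. On the $i$-th ball, $Ef(z_i+z)=Ef_i(z)$, where $f_i$
is obtained by averaging $f\,e(z_i\cdot\gamma)$ over balls of radius
$1/\rho$. By \eqref{eq:decay} and Schur's test, the map $f\mapsto(f_i)$ is
bounded from $L^2$ to $\ell^2L^2$. It is also bounded from $L^\infty$ to
$\ell^\infty L^\infty$. Interpolation and \eqref{eq:critical} give
\begin{equation}\label{eq:sparse}
 \sum_i\int_{z_i+B(\rho)}|Ef|^{q_c}\lesssim_\eta\rho^\eta\norm f_{q_c}^{q_c}
 \qquad(\eta>0).
\end{equation}

Let $X$ be a union of $N$ unit cubes, and fix an integer $T$. Put
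$\rho_0=1$, and let $\rho_{j+1}$ be the least radius that is at least
$(N\rho_j)^2$. Each $z\in X$ has an index $j<T$ with
\[
 |X\cap(z+B(\rho_{j+1}))|\le N^{1/T}|X\cap(z+B(\rho_j))|.
\]
A ball of radius $\rho_{j+1}$ contains at most $N^{1/T}$ balls of radius
$\rho_j$ with this property. So $X$ is covered by at most $TN^{1/T}$
families to which \eqref{eq:sparse} applies, with
$\rho\le(\kappa N)^{C_T}$. For small $\eta$ we obtain
\[
 \int_X|Ef|^{q_c}\lesssim N^{2/T}\norm f_{q_c}^{q_c}.
\]
If $\norm f_{q_c}=1$, then $|Ef|\le1$ and
$|\{|Ef|>s\}|\lesssim s^{-q_c/(1-2/T)}$. Take $T$ large in terms of $q$.
\end{proof}

\subsection{A bilinear gain}

For the rest of this section $Q$ is anisotropic. Write
$1/p(q)=1-(d+2)/(dq)$ for the Knapp line, so that $p(q_c)=q_c$.

\begin{lemma}\label{lem:bilinear}
Let $q_c<q<4$. There is $\beta>0$ with the following property. Suppose
that $|f_i|\le\one_{A_i}$, where $A_1,A_2$ lie in different cosets of
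$\varpi\cO^d$ and have measure at most $a\le1$. Then
\[
 \norm{Ef_1\,Ef_2}_{q/2}\lesssim a^{2/p(q)+\beta}.
\]
\end{lemma}

\begin{proof}
The kernel $\int_{|t|\le\rho}e(ts)\dd t$ is nonnegative. Plancherel in $x$
therefore gives
\[
 \int_{|t|\le\rho}\int|Ef_1\,Ef_2|^2\dd x\dd t\le
 \int_{A_1}\iint_{(A_2-\xi)^2}\int_{|t|\le\rho}
 e\bigl(t\langle y,y'\rangle-2tQ(y')\bigr)\dd t\dd y\dd y'\dd\xi .
\]
Fix $\xi$, and let $I_j$ be the part of the inner integral with
$|t|=\kappa^j$, $j\ge1$. Clearly $|I_j|\le\kappa^ja^2$, and the part with
$|t|\le1$ is at most $a^2$.

Put $g(w)=\int_{A_2-\xi}e(\langle y,w\rangle)\dd y$, so that
$\norm g_2^2\lesssim a$. We have $|y'|=1$. The unit sphere is covered by
$d$ charts $y'=r\theta$, where $|r|=1$ and one coordinate of
$\theta\in\cO^d$ equals one. In such a chart the integral over $y$ and $t$
is
\[
 \int_{|s|=\kappa^j}g(s\theta)\,e(-2srQ(\theta))\dd s .
\]
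Since $|Q(\theta)|\asymp1$, Plancherel in $r$ bounds the square of its
$L^2(\mathrm dr\,\mathrm d\theta)$ norm by
\[
 C\int\!\!\int_{|s|=\kappa^j}|g(s\theta)|^2\dd s\dd\theta
 \lesssim\kappa^{-j(d-1)}a .
\]
Hence $|I_j|\lesssim\kappa^{-j(d-1)/2}a$. Summing the smaller of the two
bounds and integrating in $\xi$ gives
\[
 \norm{Ef_1\,Ef_2}_2^2\lesssim a^{3-2/(d+1)}.
\]
This exponent is larger than $4/p(4)=3-2/d$.

For $s>q_c$, Proposition~\ref{prop:removal} gives
$\norm{Ef_1\,Ef_2}_{s/2}\lesssim a^{2/q_c}$. The deficit $2/p(s)-2/q_c$
tends to zero as $s\downarrow q_c$. Interpolate the two bounds with $s$
close to $q_c$.
\end{proof}

\subsection{The Whitney sum}

\begin{proposition}\label{prop:knapp}
If $q_c<q<\infty$ and $p=p(q)$, then $\norm{Ef}_q\lesssim\norm f_p$.
\end{proposition}

\begin{proof}
First let $q<4$ and $|f|\le\one_A$, and put $r=q/2$. Write
\[
 (Ef)^2=\sum_{j\ge0}\ \sum_{\tau\in\cO^d/\varpi^j\cO^d}H_\tau,\qquad
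 H_\tau=\sum_{\tau'\ne\tau''}Ef_{\tau'}\,Ef_{\tau''},
\]
where $\tau',\tau''$ are the cosets of $\varpi^{j+1}\cO^d$ in $\tau$. Put
$v_j=\kappa^{-jd}$. Lemma~\ref{lem:bilinear} and \eqref{eq:rescale} give
\[
 \norm{H_\tau}_r\lesssim|A\cap\tau|^{2/p}\bigl(|A\cap\tau|/v_j\bigr)^\beta .
\]

The frequencies of $H_\tau$ in $x$ lie in the coset $\tau+\tau$, and each
coset arises from $O(1)$ balls $\tau$. The projections onto distinct cosets
are orthogonal on $L^2$ and are contractions on $L^1$. By interpolation,
\[
 \Bigl\|\sum_\tau H_\tau\Bigr\|_r^r\lesssim\sum_\tau\norm{H_\tau}_r^r
 \lesssim|A|^{q/p}
 \min\Bigl\{\Bigl(\frac{|A|}{v_j}\Bigr)^{\beta r},
 \Bigl(\frac{v_j}{|A|}\Bigr)^{q/p-1}\Bigr\}.
\]
The last step uses $|A\cap\tau|\le\min(|A|,v_j)$. Since $q>p$, the sum over
$j$ is geometric in both ranges. Thus $\norm{Ef}_q\lesssim|A|^{1/p}$.

This restricted estimate holds for $q$ arbitrarily close to $q_c$.
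Marcinkiewicz interpolation with $L^1\to L^\infty$ gives strong type for all
$q>q_c$, because $p(q)<q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Proposition~\ref{prop:necessary}. Theorem~\ref{thm:critical}
and Proposition~\ref{prop:removal} give $L^{q_c}\to L^q$ for every $q>q_c$.
Interpolation with $L^1\to L^\infty$ and H\"older's inequality on $\cO^d$
give the strict range and the case $q=\infty$. For anisotropic $Q$,
Proposition~\ref{prop:knapp} gives the remaining line.
\end{proof}

\section{Transfer to curved hypersurfaces}

The proof of Theorem~\ref{thm:weighted} uses the exact phase only on balls
of a fixed radius $K$. On such a ball, a small change of the phase is
invisible to the character.

\begin{proof}[Proof of Theorem~\ref{thm:curved}]
Surface measure is comparable to Haar measure in graph coordinates. Given
$\eta>0$, each point of $\Sigma$ has a neighbourhood that is an affine image
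of the graph of a function $\phi:\cO^d\to\cO$ with $\phi(0)=0$,
$\nabla\phi(0)=0$ and
\begin{equation}\label{eq:class}
 \begin{aligned}
 |\phi(\xi+h)-\phi(\xi)-\nabla\phi(\xi)\cdot h-Q(h)|&\le\eta|h|^2,\\
 |\nabla\phi(\xi+h)-\nabla\phi(\xi)-\nabla Q(h)|&\le\eta|h|.
 \end{aligned}
\end{equation}
Here $Q$ is an anisotropic form that depends on the point but not on
$\eta$. By compactness and interpolation, it suffices to prove
$L^{q_c}\to L^q$ for these graphs, for a given $q>q_c$ and small $\eta$.

For this $q$, the proof of Proposition~\ref{prop:removal} uses
\eqref{eq:critical} with one value of $\epsilon$. Let $K$ be the radius
fixed for that value in the proof of Theorem~\ref{thm:weighted}, and take
$\eta\le1/K$. Let $E_\phi$ be the extension operator of the graph. For
$z\in B(K)$,
\[
 E_\phi f(z_0+z)=Eg(z),\qquad
 g(\xi)=f(\xi)\,e\bigl(z_0\cdot(\xi,\phi(\xi))\bigr).
\]
Hence Proposition~\ref{prop:step}, with $k=d$ and this $K$, holds for
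$E_\phi$.

The conditions \eqref{eq:class} are preserved by the rescaling
\[
 \phi\longmapsto\varpi^{-2j}\bigl(\phi(\xi_0+\varpi^jh)-\phi(\xi_0)
 -\varpi^j\nabla\phi(\xi_0)\cdot h\bigr).
\]
So the induction for $C(R)$ holds uniformly over this class, with
$\nabla\phi$ in place of $\nabla Q$ in $\omega$ and $\Phi_\tau$.

For small $\eta$, the map $(\nabla Q)^{-1}\circ\nabla\phi$ is an isometry of
$\cO^d$ onto itself and preserves measure. This justifies the change of
variables in the proof of Theorem~\ref{thm:critical}. Together with the
first line of \eqref{eq:class}, it also gives \eqref{eq:decay}. The rest of
the proof of Proposition~\ref{prop:removal} uses only that $\phi$ is
$1$-Lipschitz. Thus $E_\phi$ maps $L^{q_c}$ to $L^q$.
\end{proof}

\end{document}
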